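\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\T}{\mathbb{T}}\newcommand{\DD}{\mathbb{D}}
\newcommand{\p}{\mathfrak{p}}\newcommand{\q}{\mathfrak{q}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\PP}{\mathfrak{P}}\newcommand{\X}{\mathfrak{X}}
\newcommand{\LI}{\mathcal{L}}\newcommand{\OO}{\mathcal{O}}\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}\newcommand{\W}{\mathcal{W}}\newcommand{\Sc}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cf}{\mathbf{1}}\newcommand{\cyc}{\mathrm{cyc}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Symp}{Sp}\DeclareMathOperator{\SO}{SO}
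\DeclareMathOperator{\St}{St}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Rem}[Lem]{Remark}

\title[L-invariants in mixed signature]{L-invariants for PGL(2) over quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over a number field $F$, of parallel weight $2$ and Steinberg at a prime $\p$.
We prove that its automorphic $\LI$-invariant at $\p$ depends neither on the sign at infinity nor on the quaternion algebra used to define it.
If $F$ is a quadratic extension of a totally real field, of any signature, and $\pi$ is ordinary at the conjugate of $\p$, we prove that it equals the Fontaine--Mazur $\LI$-invariant whenever the latter is defined.
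The exceptional zero conjecture follows for modular elliptic curves over all such fields.
The proof uses no $p$-adic family through $\pi$. It rests on a theta lift from torsion cohomology classes to $p$-adic Siegel modular forms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
This article has three aims.
First, let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over a number field $F$, of parallel weight $2$ and Steinberg at a prime $\p$.
The cohomology of $\p$-arithmetic groups attaches an automorphic $\LI$-invariant to $\pi$ (see \cite{GP}), which is expected to equal the Fontaine--Mazur $\LI$-invariant.
For an elliptic curve this says that automorphic periods recover the Tate lattice.
It was conjectured in arbitrary signature by Guitart, Masdeu and \c{S}eng\"un in \cite{GMS}, and it is needed to define Stark--Heegner points on the curve.
The literature treats the following situations:
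\begin{enumerate}[1.]
\item $F=\Q$, by Greenberg--Stevens \cite{GS} and Darmon \cite{Da}, and for Shimura curves by Dasgupta--Greenberg \cite{DG} and Longo--Rotger--Vigni \cite{LRV},
\item $F$ totally real, by Spie\ss~\cite{Sp,Sp2} and Gehrmann--Rosso \cite{GR}, and in higher weight by Gehrmann--Pati \cite{GP}, and
\item base change forms, for which there are partial results of Barrera Salazar--Williams \cite{BW} and Gehrmann \cite{Ge}.
\end{enumerate}
The general proofs over totally real fields deform $\pi$ and its Galois representation in a $p$-adic family.
If $F$ has a complex place, families are too small to move in every direction.
(See \cite{BGW} for the hypotheses that this forces on the method.)
If $F$ is neither totally real nor CM, the families are in general not known to carry Galois representations.

Our main result (Theorem \ref{main}) is the equality of the two $\LI$-invariants when $F$ is a quadratic extension of a totally real field $k$.
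We assume that the Fontaine--Mazur $\LI$-invariant is defined and that $\pi$ is ordinary at the conjugate of $\p$ over $k$.
The first condition is automatic for modular elliptic curves, and the second if $\p$ is not split over $k$.
There is no condition on the signature of $F$, on $p$, on the level, or on the residual representation.

The idea is to lift $\pi$ to a Siegel modular form $\Phi$ of weight $2$ over $k$, as Harris, Soudry and Taylor do in \cite{HST}.
Under a subgroup $\SL_2(F_\p)$ of the Siegel Levi, $\Phi$ generates a Steinberg representation in a space of $p$-adic modular forms.
We show that this embedding extends to exactly those of Breuil's extensions that the Galois representation predicts (Proposition \ref{galside}).
We also show that it extends to those that occur in the completed cohomology of $\PGL_2$ (Proposition \ref{autside}).
The second step needs a theta lift of torsion classes, which we obtain from the coherent cohomology of a non-ample line bundle on an abelian scheme.
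The use of such bundles to make the Kudla--Millson lift algebraic is an idea of Kallal \cite{Ka}.
We prove the version we need.

Our second aim is to show, for every number field, that the automorphic $\LI$-invariant is independent of the sign at infinity and invariant under the Jacquet--Langlands correspondence (Theorem \ref{indep}).
Independence of the sign was conjectured by Spie\ss~in \cite{Sp} for totally real fields.
Gehrmann proved it in \cite{Ge} for the cyclotomic $\LI$-invariant of a $p$-ordinary representation, under a simultaneous non-vanishing hypothesis.
We follow his strategy of factoring the $L$-function of a base change.
In place of $p$-adic $L$-functions we use Mazur--Tate elements \cite{MT} with auxiliary tame ramification, which see every direction and need no ordinarity.

Finally, we draw the consequences for modular elliptic curves over quadratic extensions of totally real fields: the commensurability of period lattices (Corollary \ref{periods}) and the exceptional zero conjecture of Mazur, Tate and Teitelbaum \cite{MTT} (Corollary \ref{ezc}).

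\subsection*{Notations}
We fix a prime $p$ and an isomorphism $\C\cong\C_p$.
We let $\Omega\subseteq\C_p$ be a finite extension of $\Q_p$, which we enlarge when necessary.
Its ring of integers is $R$, and $R_n=R/p^n$.
The absolute Galois group of a field $L$ is $\Gal_L$, and $\cyc$ is the cyclotomic character.
The reciprocity map sends uniformizers to arithmetic Frobenius elements.
We write $\cf_X$ for the characteristic function of a set $X$.

\subsection*{Setup}
\textit{A number field.}
We fix a number field $F$ with adele ring $\A$ and with $\delta$ complex places, and a prime $\p\mid p$ of $F$.
We write $\OO$ for the valuation ring of $F_\p$, $\varpi$ for a uniformizer and $\ord$ for the normalized valuation.

\textit{An automorphic representation.}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$, cohomological for the trivial coefficient system, with $\pi_\p$ the Steinberg representation.
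Its Hecke eigenvalues $a_\fl$ are algebraic integers.
They generate a finite extension $\Q_p(\pi)$ of $\Q_p$.
We call $\pi$ \emph{ordinary} at $v\mid p$ if there are a character $\xi_0\colon F_v^\times\to R^\times$ and a vector $\phi_0\neq0$ in $\pi_v$, fixed by $\left(\begin{smallmatrix}1&\OO_v\\0&1\end{smallmatrix}\right)$, such that
\begin{equation}\label{ordinary}
\sum_{b\in\OO_v/y}\begin{pmatrix}y&b\\0&1\end{pmatrix}\phi_0=\xi_0(y)\phi_0\qquad\text{for all }y\in\OO_v\setminus\{0\}.
\end{equation}
The Steinberg representation satisfies this with $\xi_0=1$.

\textit{A quaternion algebra.}
Let $D$ be a quaternion algebra over $F$, split at $\p$, such that $\pi$ has a Jacquet--Langlands transfer $\pi_D$ to $G=D^\times/F^\times$.
Let $q$ be the number of Archimedean places at which $D$ is split.
A superscript $+$ denotes the intersection with the identity component at infinity.
A \emph{sign} is a character $\epsilon$ of $\pi_0(G_\infty)$.

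\section{Automorphic L-invariants}
We recall the definition in an integral form.
References are \cite{Sp}, \cite[\S2]{Ge} and \cite[\S3]{GP}.

\subsection{Extensions of the Steinberg representation}
For $A=R$ or $R_n$ put $\St(A)=C(\mathbb{P}^1(F_\p),A)/A$.
Let $\lambda\colon F_\p^\times\to R$ be a continuous homomorphism.
Following Breuil \cite{Br}, let $\E_\lambda(A)$ be the module of pairs $(f,a)\in C(F_\p^2\setminus\{0\},A)\times A$ with
\[
f(tv)=f(v)+a\lambda(t)\qquad(t\in F_\p^\times),
\]
modulo constant functions.
It is an extension of $G_\p$-modules
\[
0\longrightarrow\St(A)\longrightarrow\E_\lambda(A)\longrightarrow A\longrightarrow0,
\]
whose class is linear in $\lambda$.
We describe $f$ by the function $z\mapsto f(z,1)$ on $F_\p$.
For example, $\lambda(z)\cf_{|z|>1}$ lifts $1\in A$.

\subsection{Cohomology classes}\label{classes}
For a neat level $K^\p$ and an $R[G_\p]$-module $M$ let $\HH^i(K^\p,M,A)$ be the cohomology of $G(F)^+$ with values in the maps
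$G(\A^{\p,\infty})/K^\p\to\Hom_R(M,A)$.
If $D$ is split we use compact supports: we read $\HH^i(G(F)^+,-)$ as $\HH^{i-1}(G(F)^+,\Hom(\mathrm{Div}_0\mathbb{P}^1(F),-))$.
This does not change $\pi$-isotypic parts.

The $(\pi_D,\epsilon)$-part of $\HH^q(K^\p,\St(R),R)\otimes\Omega$ is a model of $(\pi_D^{\p,\infty})^{K^\p}$.
The \emph{automorphic $\LI$-invariant}
\[
\LI_\p(\pi_D)^\epsilon\subseteq\Hom_{\mathrm{cont}}(F_\p^\times,\Omega)
\]
is the span of those $\lambda$ for which the boundary map of $\E_\lambda$ kills this part.
It is a hyperplane that does not contain $\ord$.
It is independent of $K^\p$ and agrees with the invariant that \cite{GP} defines with locally analytic functions.
We write $\lambda\mapsto\LI_\lambda(\pi_D)^\epsilon$ for the linear form with this kernel and with value $1$ at $\ord$.
Twisting by a quadratic character that is trivial at $\p$ only changes the sign \cite[\S2]{Ge}.

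Let $\kappa\in\HH^q(K^\p,\St(R),R)$ lie in the $(\pi_D,\epsilon)$-part, and let $\lambda\in\LI_\p(\pi_D)^\epsilon$ be $R$-valued.
Then a non-zero multiple of $\kappa$ lifts to $\HH^q(K^\p,\E_\lambda(R),R)$, and so does the same multiple of every $G(\A^{\p,\infty})$-translate of $\kappa$.
Evaluating the lift gives, for all $n$, equivariant maps to the cohomology of the locally symmetric spaces of $G$:
\begin{equation}\label{completed}
\E_\lambda(R_n)\longrightarrow\varinjlim_{K_\p}\HH^q_c(X^G_{K_\p K^\p},R_n).
\end{equation}

\section{Toric periods}
We read off $\LI$-invariants from Mazur--Tate elements and compare them by factoring $L$-functions.
The number field $F$ is arbitrary until Section \ref{splitting}.

\subsection{An exceptional zero formula}
Let $T\subseteq G$ be a maximal torus that is split at $\p$ and at every Archimedean place at which $D$ is split.
If $D$ is split we take the diagonal torus.
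We identify $x\in T_\p=F_\p^\times$ with $\diag(x,1)$ and put $C_T=T(F)^+\backslash T(\A^\infty)$.
Let $U=U_\p U^\p\subseteq T(\A^\infty)$ be open and compact with $U^\p\subseteq K^\p$.
After a choice of orientation, the free abelian group $\Delta_U=T(F)^+\cap U$ has a fundamental class $[\Delta_U]$ of degree $q$.
(For split $D$ its rank is $q-1$, and we tensor with the divisor $\infty-0$.)

The group $T_\p$ acts on locally constant functions $w\colon C_T/U^\p\to M$ by $(xw)(t)=x.w(tx)$.
For $\kappa\in\HH^q(K^\p,M,A)$ and $U_\p$-invariant $w$ put
\[
P_U(w)=\sum_{t\in C_T/U}\big\langle\kappa(t^\p)(t_\p.w(t)),[\Delta_U]\big\rangle\in A.
\]
We write $P$ for $P_U$ when $U_\p=\OO^\times$.
Reindexing the sum, respectively the projection formula, gives
\begin{equation}\label{formal}
P_U(xw)=P_U(w),\qquad P_U(w)=P\Big(\sum_{u\in\OO^\times/U_\p}uw\Big).
\end{equation}
For $\kappa$ as in Section \ref{classes}, the \emph{Mazur--Tate element} $\theta\in R[C_T/U]$ is the measure $\theta(H)=P_U(H\cdot\cf_{U_\p})$.
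By \eqref{formal}, $\theta(H)$ is the value of $P$ at $t\mapsto H(tz)\cf_{\OO^\times}(z)$.

\begin{Pro}\label{ezf}
Suppose that $c=\LI_\lambda(\pi_D)^\epsilon$ lies in $R$ and that $\kappa$ lifts to $\E_{\lambda-c\ord}$.
Let $h,H\colon C_T/U\to R_n$ satisfy $h(tx)=h(t)$ and $H(tx)=H(t)+\lambda(x)h(t)$ for $x\in T_\p$. Then
\[
\theta(h)=0\qquad\text{and}\qquad\theta(H)=c\,P(h\cdot\cf_\OO).
\]
\end{Pro}
\begin{proof}
We have $h\cf_{\OO^\times}=(1-\varpi)(h\cf_\OO)$, which gives the first claim.
The function
\[
w(t)=\big(H(tz)-c\,h(t)\ord(z)\big)\cf_{|z|>1}
\]
takes values in $\E_{\lambda-c\ord}(R_n)$, lifts $h$ and is $\OO^\times$-invariant.
Modulo constants,
\[
(\varpi w-w)(t)=H(tz)\cf_{\OO^\times}(z)-c\,h(t)\cf_{\varpi\OO}(z).
\]
Apply the functional $P$ of the lift of $\kappa$ and use \eqref{formal}.
\end{proof}

\subsection{Factorizations}\label{factor}
Fix a prime $\q\nmid2p$ at which $\pi$ is unramified.
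For a quadratic character $\chi$ put $\varepsilon_v(\chi)=\chi_v(-1)\varepsilon(\pi_v\otimes\chi_v,1/2)$.

\begin{Def}
A pair $(\chi_1,\chi_2)$ of Hecke characters of finite order is \emph{admissible} if $\chi_1/\chi_2$ has order two, $\chi_{1,\p}=\chi_{2,\p}=1$, $\chi_{1,\q}=\chi_{2,\q}$ and
\[
L(\pi\otimes\chi_1,1/2)\,L(\pi\otimes\chi_2,1/2)\neq0.
\]
For non-split $D$ it is \emph{$D$-admissible} if moreover the $\chi_i$ are quadratic, they agree at the Archimedean places where $D$ is split, and $\varepsilon_v(\chi_1)\neq\varepsilon_v(\chi_2)$ exactly where $D$ is ramified.
\end{Def}

Given an admissible pair, let $L/F$ be the quadratic extension cut out by $\chi_1/\chi_2$, let $\pi_L$ be the base change, and put $\chi=\chi_1\circ N_{L/F}$.
The prime $\p$ splits as $\PP\PP'$.
We consider the Mazur--Tate elements $\theta_1,\theta_2,\theta_L$ of $\pi,\pi,\pi_L$ with the signs $\epsilon_1,\epsilon_2,\epsilon_L$ of $\chi_1,\chi_2,\chi$.
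By Galois symmetry the $\LI$-invariants of $\pi_L$ at $\PP$ and $\PP'$ with sign $\epsilon_L$ agree.
We write $\LI_\lambda(\pi_L)$ for both.

If the pair is $D$-admissible, then $T=L^\times/F^\times$ embeds in $G$, and $\chi$ is a character of $C_T$, of sign $\epsilon$ say.
By the theorem of Tunnell and Saito, every local component of $\pi_D$ has a non-zero $(T_v,\chi_v)$-equivariant functional \cite[Theorem 1.3]{YZZ}.
We then also consider the element $\theta_D$ of $\pi_D$ with sign $\epsilon$.

Let $S$ consist of the Archimedean places and the places other than $\p,\q$ at which any of these data is ramified.
We choose the following vectors.
\begin{itemize}
\item Above $S$, fixed vectors on which the local toric functionals do not vanish. At infinity the vectors given by the cohomology class have this property.
\item Above $\q$, the vector $\chi_{1,\q}^{-1}\cf_{\OO_\q^\times}$ of the Kirillov model.
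\item Above $\p$, the vector $\cf_{U_\p}$ with $U_\p=1+\p^m$. It is a translate of $\cf_\OO$.
\item Above a varying prime $\fl$ that splits in $L$, the translate of the spherical vector by $\left(\begin{smallmatrix}1&\varpi_\fl^{-1}\\0&1\end{smallmatrix}\right)$, with $U_\fl=1+\fl$.
\item Elsewhere the spherical vector, with $U_v$ maximal.
\end{itemize}
Thus all classes that occur are translates of finitely many fixed ones.

Let $\mu$ run through the characters of $C_T/U$ that are trivial at $S$ and unramified at $\q$.
Hecke's integral expresses $\theta_i(\chi_i\mu)$ as a constant times $z_\p z_\fl$ times the central $L$-value without its Euler factors at $S\cup\{\p,\q,\fl\}$.
Here $z_v$ is $[\OO_v^\times:U_v]$ times the local zeta integral of the chosen vector.
The same holds over $L$, with the same local factors. Hence
\begin{equation}\label{cycfac}
\theta_L(\chi\cdot\mu\circ N_{L/F})=c_1\,\theta_1(\chi_1\mu)\,\theta_2(\chi_2\mu).
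\end{equation}
At a split place, the local integral in Waldspurger's formula \cite[Theorem 1.4]{YZZ} for a character $\nu$ is $\nu(-1)$ times the product of the zeta integrals for $\nu$ and $\nu^{-1}$. Hence
\begin{equation}\label{antifac}
\theta_L(\chi\mu)=c_2\,\mu_\p(-1)\mu_\fl(-1)\,\theta_D(\chi\mu)\,\theta_D(\chi\mu^{-1}).
\end{equation}
Finally, for an unramified character $\nu$ one has $z_\fl=(\mathcal N\fl-1)L(\pi_\fl\otimes\nu,1/2)-\mathcal N\fl$.
Put
\[
e_\fl=\chi_1(\fl)\big(a_\fl-\chi_1(\fl)-\chi_1(\fl)^{-1}\big).
\]
Using the vector $\cf_\OO$ above $\p$, we get in the four cases
\begin{equation}\label{values}
P(\chi_i\cf_\OO)=c_{3,i}\,e_\fl,\qquad P(\chi\,\cf_\OO\otimes\cf_\OO)=c_4\,e_\fl^2,\qquad P(\chi\cf_\OO)=c_5\,e_\fl.
\end{equation}
All constants in \eqref{cycfac}--\eqref{values} are non-zero and independent of $m$, $\fl$ and $\mu$.

\begin{Pro}\label{compare}
Fix an element $\tau$ of an inertia group at $\q$.
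There are an open subgroup $\Lambda\subseteq\Hom_{\mathrm{cont}}(F_\p^\times,\Z_p)$ and a function $a\colon\Lambda\to\Q_p(\pi)$ with the following property.
For every admissible pair there is $c\neq0$ such that
\[
\LI_\lambda(\pi_L)^2=c\,\LI_\lambda(\pi)^{\epsilon_1}\LI_\lambda(\pi)^{\epsilon_2}
\]
for all $\lambda\in\Lambda$ with $a(\lambda)\neq\chi_1(\tau)+\chi_1(\tau)^{-1}$.
For a $D$-admissible pair there is also $c'\neq0$ with $\LI_\lambda(\pi_L)^2=c'\,(\LI_\lambda(\pi_D)^\epsilon)^2$ for these $\lambda$.
\end{Pro}
\begin{proof}
By Kummer theory there is an open subgroup $\Lambda$ such that for every $\lambda\in\Lambda$ some $\sigma_\lambda\in\Gal_{F_\p(\mu_{p^\infty})}$ satisfies
$\sigma_\lambda(x^{1/p^n})=\zeta_{p^n}^{\lambda(x)}x^{1/p^n}$ for all $x\in F_\p^\times$ and all $n$.
Choose distinct primes $\fl_j$ with Frobenius elements converging to $\sigma_\lambda\tau$ in $\Gal_F$.
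After passing to a subsequence, $a_{\fl_j}$ converges. Let $a(\lambda)$ be the limit.

Fix the pair and $\lambda$.
Let $S'$ be a finite set of places of $L$ with trivial $S'$-class group, containing the places above $S$ and $p$ and none above $\q$.
Then $\tau$ fixes all $p$-power roots of $S'$-units.
Given $n$, take $\fl=\fl_j$ with $j$ large.
This prime splits in $L$, satisfies $\chi_1(\fl)=\chi_1(\tau)$, and at a prime $\mathfrak L\mid\fl$ the $p^n$-th power residue symbol agrees with $\lambda$ on $S'$-units.
So there is a homomorphism
\[
\ell\colon\A_L^\times/L^\times\longrightarrow\Z/p^n
\]
that equals $\lambda$ at $\PP$, vanishes at the other places of $S'$, is tame at $\mathfrak L$ and is unramified elsewhere.
Let $\ell'$ be its conjugate.
Then $\ell+\ell'=\ell^+\circ N_{L/F}$, where $\ell^+$ is the restriction of $\ell$ to $\A^\times$, and $\ell^-=\ell-\ell'$ factors through $\A_L^\times/\A^\times$.
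Both $\ell^+$ and $\ell^-$ have component $\lambda$ at $\p$.

Proposition \ref{ezf} applies after multiplying $\ell$ and the classes by powers of $p$ that do not depend on $n$ or $j$.
We suppress these and write $\equiv$ for congruence modulo $p^{n-O(1)}$.
The proposition gives $\theta_L(\chi\ell^2)=\theta_L(\chi\ell'^2)=0$.
Applying it at $\PP$ and then at $\PP'$ we get
\[
\theta_L\big(\chi(\ell\pm\ell')^2\big)=\pm2\,\theta_L(\chi\ell\ell')\equiv\pm2c_4\,\LI_\lambda(\pi_L)^2e_\fl^2.
\]
As \eqref{cycfac} and \eqref{antifac} hold for all $\mu$, they are identities in the group rings of finite groups through which $\ell^+$ and $\ell^-$ factor.
If $\theta,\theta'$ have total mass zero, $t$ is a group element and $l$ is additive, then $(t\theta\theta')(l^2)=2\theta(l)\theta'(l)$.
Therefore
\begin{align*}
\theta_L\big(\chi(\ell+\ell')^2\big)&\equiv2c_1c_{3,1}c_{3,2}\,\LI_\lambda(\pi)^{\epsilon_1}\LI_\lambda(\pi)^{\epsilon_2}e_\fl^2,\\
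\theta_L\big(\chi(\ell-\ell')^2\big)&\equiv-2c_2c_5^2\,(\LI_\lambda(\pi_D)^\epsilon)^2e_\fl^2.
\end{align*}
By the condition on $a(\lambda)$ the valuation of $e_\fl$ is bounded. Let $n\to\infty$.
\end{proof}

\subsection{Independence of choices}
We use the theorem of Friedberg and Hoffstein \cite[Theorems A and B]{FH}.
Let $\pi'$ be a unitary cuspidal representation of $\GL_2(\A)$, and consider the quadratic characters $\eta$ with prescribed components at finitely many places.
Infinitely many of them satisfy $L(\pi'\otimes\eta,1/2)\neq0$, provided that $\pi'$ is not self-dual or that one of these twists has root number $1$.

\begin{Thm}\label{indep}
For every number field $F$, the $\LI$-invariant $\LI_\p(\pi_D)^\epsilon$ is independent of $D$ and of $\epsilon$.
\end{Thm}
\begin{proof}
First let $D$ be split and let $\epsilon_1,\epsilon_2$ be signs.
Choose an odd prime $N$ with $\zeta_N+\zeta_N^{-1}\notin\Q_p(\pi)$ and choose $\q$ with $\mathcal N\q\equiv1\bmod N$.
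Let $\chi_0$ be a Hecke character of order $N$, trivial at $\p$ and ramified at $\q$.
Take $\tau$ in a pro-$N$ subgroup of inertia with $\chi_0(\tau)=\zeta_N$.
Since $\pi\otimes\chi_0$ is not self-dual, two quadratic twists of $\chi_0$ form an admissible pair with signs $\epsilon_1,\epsilon_2$.
The first identity of Proposition \ref{compare} then holds on all of $\Lambda$, which is Zariski dense.
By unique factorization the three linear forms in it are proportional, and hence equal.
We write $\LI_\lambda(\pi)$ for this form.

Now let $D$ be non-split and let $\epsilon$ be a sign.
We prescribe local quadratic characters at $\q$, at infinity and wherever $\pi$ is ramified.
Where $D$ is split we take $\chi_{1,v}=\chi_{2,v}$, trivial at $\p$ and equal to $\epsilon_v$ at infinity.
Where $D$ is ramified, $\pi_v$ is square-integrable, so $\varepsilon_v$ takes both values \cite{Wa}. There we take $\varepsilon_v(\chi_1)\neq\varepsilon_v(\chi_2)$.
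After exchanging the two characters at one such place if necessary, both global root numbers are $1$.
So there is a $D$-admissible pair of sign $\epsilon$ with any given quadratic component at $\q$.

Let $\tau$ generate tame inertia, and take one pair with $\chi_1(\tau)=1$ and one with $\chi_1(\tau)=-1$.
For every $\lambda\in\Lambda$, Proposition \ref{compare} applies to one of them.
Thus $\Lambda$ is covered by two quadrics of the form $(\LI_\lambda(\pi_D)^\epsilon)^2=c\,\LI_\lambda(\pi)^2$.
One of these equations holds identically, and the two linear forms are equal.
\end{proof}

From now on we write $\LI_\p(\pi)$ for this hyperplane.

\subsection{Splitting the prime}\label{splitting}
The next result reduces our main theorem to primes that are split over the totally real subfield.
Its proof propagates non-vanishing by congruences, in the spirit of Kriz and Nordentoft \cite{KN}.

\begin{Pro}\label{split}
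Let $F$ be a quadratic extension of a totally real field $k$ with $\delta\geq1$, and suppose that $\p$ is not split over $k$.
There is a totally real quadratic extension $k'/k$ such that $\p=\PP\PP'$ splits in $L=Fk'$, the primes $\PP$ and $\PP'$ are conjugate over $k'$, and $\LI_\PP(\pi_L)=\LI_\p(\pi)$.
\end{Pro}
\begin{proof}
Fix $\C\cong\C_2$.
Choose $N,\q,\tau,\chi_0$ as in the first part of the last proof.
We also require that $\zeta_N+\zeta_N^{-1}\notin\Q_2(\pi)$, that $\q$ is split over $k$, and that $\chi_0$ is unramified at its conjugate $\bar\q$.
Let $\chi$ be a quadratic twist of $\chi_0$ with the same components at $\p,\q,\bar\q$ and with $L(\pi\otimes\chi,1/2)\neq0$.
Let $\Sigma$ be a finite set of places of $k$ containing those below $2\infty\p\q$ and below the ramification of $F/k$, $\pi$ and $\chi$.
We take it so large that $k$ and $F$ have trivial $\Sigma$-class groups.

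Fix $n$, and let $M$ be generated over $F$ by the $2^n$-th roots of all $\Sigma$-units.
It is Galois over $k$ of $2$-power degree, so $\tau$ acts trivially on it.
Let $v_1,\dots,v_\delta$ be the real places of $k$ that become complex in $F$, with complex conjugations $c_i$.
Choose distinct primes $l_i\notin\Sigma$ of $k$ with Frobenius close to $c_i\tau$.
Then $\fl_i=l_i\OO_F$ is prime and splits completely in $M$. Moreover,
\[
\chi(\fl_i)=\chi(c_i\tau c_i^{-1})\chi(\tau)=\zeta_N.
\]
As $\fl_i$ splits in $M$, there is a Hecke character $\psi_i$ of $F$ of order $2^n$ that is trivial above $\Sigma$, totally ramified at $\fl_i$ and unramified elsewhere.
On $\Sigma$-units of $k$ the Legendre symbol at $l_i$ is the sign at $v_i$.
So there is a quadratic character $\eta_i$ of $k$, ramified exactly at $l_i$ and $v_i$ and trivial on the rest of $\Sigma$.
Comparing local components gives $\eta_i\circ N_{F/k}=\psi_i^{2^{n-1}}$.
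Put $\psi=\prod\psi_i$, and let $k'$ be cut out by $\eta_{F/k}\prod\eta_i$.
This field is totally real, and its completion above $\p\cap k$ is $F_\p$.
The extension $L/F$ is cut out by $\psi^{2^{n-1}}$.

Take a class for $\pi$ with algebraic integer coefficients and non-zero $\chi$-period, independent of $n$.
Translate it at every $\fl_i$ as in Section \ref{factor}.
There is $f\in\OO_{\C_2}[X]$ with $f(\zeta_{2^n}^j)=P(\chi\psi^j\cf_\OO)$ for all $j$, and this value is a multiple of $L(\pi\otimes\chi\psi^j,1/2)$.
By \eqref{values}, $f(1)$ is a fixed non-zero constant times $\prod_i(a_{\fl_i}-\zeta_N-\zeta_N^{-1})$.
So its valuation is bounded independently of $n$.

Suppose that $f(\zeta)f(-\zeta)=0$ for all $\zeta\in\mu_{2^n}$.
Then for $2\leq m\leq n$ at least half of the primitive $2^m$-th roots of unity are roots of $f$.
This gives $v_2(f(1))\geq(n-1)/2$, which is false for large $n$.
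So for some $n$ and $j$ the pair $(\chi\psi^j,\chi\psi^{j+2^{n-1}})$ is admissible.
Proposition \ref{compare} applies to it for all $\lambda\in\Lambda$ and gives the claim.
\end{proof}

\section{P-adic Siegel modular forms}
We determine which extensions of the Steinberg representation occur in a space of $p$-adic Siegel modular forms.
In this section $k$ is a totally real field with a prime $\wp$ such that $k_\wp=F_\p$.

\subsection{The Igusa tower}
Let $MN\subseteq\GSp_4$ be the Siegel parabolic, with $[m,\nu]=\diag(m,\nu\,{}^tm^{-1})\in M$.
We embed $\SL_2$ by $m\mapsto[m,1]$ and write $N_2$ for its upper unipotent subgroup.
Put $d(y)=[y,y]$ and $t(y)=[\diag(y,1),y]$.
A \emph{modular form} is a holomorphic automorphic form on $\GSp_4(\A_k)$ of even parallel scalar weight $w$ and with trivial central character.
Above $p$ we multiply the usual action of $[m,\nu]$ by $|\det(m)/\nu|^{-w}$, so that it acts on Fourier coefficients by substitution.

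Fix a small open subgroup $Z_0$ of the centre of $M(\OO)$ and a neat level $K^\wp$ away from $\wp$, which is a principal congruence subgroup at the other primes above $p$.
We consider levels
\[
K=(\bar N_0K_0Z_0N_0)\,K^\wp.
\]
Here $K_0\subseteq\SL_2(k_\wp)$ is open and compact, $N_0\subseteq N(k_\wp)$ is a $K_0$-stable $\OO$-lattice, and $\bar N_0$ is a small lattice in the opposite unipotent group.
By Chevalley's theorem on units we may shrink $K^\wp$ away from $p$ so that every unit of $k$ in $\nu(K)$ is the square of a unit in $Z_0K^\wp$.
The components of the Shimura variety $X_K$ are then quotients by arithmetic subgroups of $\Symp_4(k)$.
Each carries a principally polarized abelian scheme $A$ with $\OO_k$-action, whose Hodge line bundle we call $\omega$.

Normalize in $X_K$ the minimal compactification of the Siegel moduli space over $\OO_{\C_p}$, and complete its ordinary locus $p$-adically.
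Let $\X_K$ be the part of the interior on which the level structure matches the standard Lagrangian with the multiplicative part of $A[p^\infty]$.
It is open and closed there, meets every component and does not depend on $\bar N_0$.
A modular form is \emph{integral} if it restricts to a section of $\omega^w$ on $\X_K$.
We use the following standard consequences of Serre--Tate theory (cf.~\cite[Chapter 8]{Hi}), which do not require $p$ to be unramified in $k$.
\begin{enumerate}
\item[(I1)] Replacing $K_0$ by an open normal subgroup $K_0'$ gives a finite \'etale Galois cover of $\X_K$ with group $K_0/K_0'$.
\item[(I2)] Shrinking $N_0$ gives a finite flat cover, which on formal neighbourhoods is an isogeny of formal tori. Its trace is divisible by its degree. So the averaging operator $e_{N_0}$ preserves integrality. The same holds at the other primes above $p$.
\item[(I3)] The groups $\GSp_4(\A_k^{p,\infty})$ and $MN(k\otimes\Q_p)$ preserve integrality. If $w\equiv2\bmod 2(p-1)p^n$, there is an equivariant identification $\omega^w/p^n=\omega^2/p^n$. The element $d(p)^{-1}\in M(k\otimes\Q_p)$ acts by $A\mapsto A/A[p]^0$, and a power of it lifts a power of Frobenius.
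\end{enumerate}

Put $\V_n(K)=\HH^0(\X_K,\omega^2/p^n)$ and $\V_n=\bigcup_K\V_n(K)$.
An element of $\V_n(K)$ is \emph{classical} if it is the reduction of an integral modular form of level $K$ and of weight $w>4$ as in (I3).
Multiplying by lifts of powers of the Hasse invariant, we see that classical elements form a submodule.
It contains the reductions of integral forms of weight $2$.
The Jacquet module
\[
\W_n=\V_n\Big/\bigcup_{N_0}\ker(e_{N_0})
\]
is a smooth representation of $\SL_2(k_\wp)$.

\begin{Lem}\label{lifting}
\begin{enumerate}[(a)]
\item For every $K$ there is an $s$ such that, for all $n$, every element of $p^s\V_n(K)$ is classical.
\item Let $K'\subseteq K$ be as in \textup{(I1)}. Modulo $p^n$, every integral cusp form $\Phi$ of weight $2$ and level $K$ is the trace of a classical element of $\V_n(K')$.
\end{enumerate}
\end{Lem}
\begin{proof}
We descend to a finite extension of $\Z_p$, with uniformizer $\varpi'$, over which the special fibres are geometrically reduced.
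The completed ordinary locus of the minimal compactification is affine and normal.
Its boundary is flat of relative codimension $2[k:\Q]$ by \cite[Theorems 1 and 3]{MP}.
So the special fibre $Z$ of the boundary has codimension at least $3$.
For a line bundle, $\HH^0_Z$ and $\HH^1_Z$ therefore vanish.
By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA}, $\HH^2_Z$ is finitely generated, and hence killed by some $p^s$.

In particular idempotents extend over $Z$, so $\X_K=\operatorname{Spf}B\setminus Z$ for a normal ring $B$.
The cokernel of $\HH^0(\operatorname{Spec}B,\omega^2)\to\V_n(K)$ is $\HH^2_Z(\omega^2)[p^n]$.
Extend a section over $B$ by zero to the rest of the ordinary locus.
Modulo $p^n$, it becomes a modular form after multiplication by a high power of a lift of the Hasse invariant.
This proves (a).

Let $I\subseteq B$ be the ideal of the boundary, and let $J\subseteq B$ be the trace of the corresponding ring for $K'$.
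By (I1) and flatness of the boundary, $J+p^nB$ contains a power of $I$.
Let $\varphi$ be the lift of a power of Frobenius given by (I3).
It preserves $I$, and $B/I$ is torsion-free. Hence $\varphi(I)\subseteq(I,\varpi')I$.
Since $\Phi\in I\omega^2$, we get $\varphi^m\Phi\in(J+p^nB)\omega^2$ for large $m$.
So $\varphi^m\Phi$ is a trace modulo $p^n$.
Now apply $\varphi^{-m}$, followed by averaging over $K\cap N(k\otimes\Q_p)$.
This operator preserves integrality by (I2), commutes with $K_0$ and is a left inverse of $\varphi^m$.
This proves (b).
\end{proof}

\subsection{A relation in the Hecke algebra}
Let $K(m)$ be the level consisting at $\wp$ of the elements of $\GSp_4(\OO)$ that lie in $Z_0N_2N$ modulo $\wp^m$.
For $y\in\OO\setminus\{0\}$, the commuting operators
\[
\xi(y)=e_{N(\OO)}\,d(y),\qquad\beta(y)=e_{N(\OO)}\sum_{u\in N_2(\OO/y)}u\,t(y)d(y)
\]
act on forms of level $K(m)$ and preserve integrality.
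Consider the $R$-algebra generated by these and by the spherical Hecke operators outside a finite set.
Let $\T$ be its closure in $\prod_{w>4,\,m}\End M_w(K(m))$.
This is a profinite ring, and it acts continuously on classical elements of $\V_n(K(m))$.
Let $e\in\T$ be the ordinary idempotent of $\xi(\varpi)\beta(\varpi)$.
Then $\xi$ and $\beta$ extend to characters $k_\wp^\times\to(e\T)^\times$, and we put $\alpha=\beta/\xi$.
On images in $\W_n$, the operator $\alpha(y)^2$ acts as the Hecke operator $\sum_{u\in N_2(\OO/y^2)}u\diag(y,y^{-1})$ of $\SL_2$.

Let $\Pi$ be a cuspidal representation generated by a form of weight $w>4$.
By \cite{Mok} and \cite[Theorem 2.7.1]{BCGP} it has a semisimple Galois representation $\rho_\Pi\colon\Gal_k\to\GSp_4(\overline\Q_p)$, which we normalize to have multiplier $\cyc$.
It is de Rham with weights $w-1,1,0,2-w$.
If it is irreducible, then at every finite place it is pure and compatible with the local Langlands correspondence, including monodromy.
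The non-cuspidal part of $M_w$ is spanned by convergent Eisenstein series.
These are eigenforms for the spherical Hecke operators, with reducible Galois representations.
By Chebotarev's theorem the traces glue to a continuous pseudocharacter $\Tr\colon\Gal_k\to\T$.
So every continuous character $x$ of $\T$ has a semisimple Galois representation $\rho_x$.

For the rest of this section let $x\colon e\T\to R$ satisfy the following conditions.
\begin{itemize}
\item[($*$)] We have $x\circ\alpha=1$, and $\rho_x$ is absolutely irreducible. Its restriction to $\Gal_{k_\wp}$ is $\rho_1\oplus\rho_2$. Here $\rho_1$ is an extension of $1$ by $\cyc$ whose Kummer class $q_x\in\widehat{k_\wp^\times}\otimes\Omega$ has $\ord(q_x)\neq0$, while $\det\rho_2=\cyc$ and $\rho_2^{\mathrm{ss}}\not\cong1\oplus\cyc$.
\end{itemize}
Let $t_0=\varpi$, and let $t_1,\dots,t_r$ be topological generators of $\OO^\times$.
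Let $K^{(0)}=\SL_2(\OO)$ and $K^{(1)}$ be the two maximal compact subgroups of $\SL_2(k_\wp)$ that contain the standard Iwahori subgroup.

\begin{Pro}\label{relation}
There are $b_0,\dots,b_r\in e\T$ such that:
\begin{enumerate}[(a)]
\item $\sum_ib_i(\alpha(t_i)^2-1)=0$, and $\sum_it_i\otimes x(b_i)$ is a non-zero multiple of $q_x$. In particular $x(b_0)\neq0$.
\item $b_0$ kills every form of weight $w>4$ and level $K(m)$ that is fixed by $K^{(0)}$ or by $K^{(1)}$.
\end{enumerate}
\end{Pro}
\begin{proof}
Choose $g_1,\dots,g_{16}\in\Gal_k$ whose images under $\rho_x$ are linearly independent, and put $f=e\det(\Tr(g_ig_j))$.
Then $x(f)\neq0$, and the image of $f$ lies in the ordinary parts of the cuspidal $\Pi$ with irreducible $\rho_\Pi$.
For such a $\Pi$, the semisimplified parameter of $\Pi_\wp$ consists of
\[
(\xi|\cdot|^{w-3/2})^{\pm1}\quad\text{and}\quad(\alpha|\cdot|^{1/2})^{\pm1}.
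\]
The four slopes are distinct, so the ordinary part of $\Pi_\wp$ is a line.
They also match the Hodge--Tate weights.
By weak admissibility $\rho_\Pi|_{\Gal_{k_\wp}}$ is upper triangular.
Its diagonal characters satisfy $\psi_2=\cyc\cdot\alpha^{-1}$, $\psi_3=\alpha$ and $\psi_1\psi_4=\cyc$.

Choose $\tau\in\Gal_{k_\wp}$ with $\cyc(\tau)\neq1$ and $\operatorname{tr}\rho_2(\tau)\neq1+\cyc(\tau)$.
In $e\T[\Gal_{k_\wp}]$ put
\[
u=\tau^2-(\Tr-\psi_2-\psi_3)(\tau)\,\tau+\cyc(\tau),\qquad u_2=u(\tau-\psi_3(\tau)),\qquad u_3=u(\tau-\psi_2(\tau)).
\]
For $g\in\Gal_k$ define $c(\sigma)=f\Tr(g\,u_2\,\sigma\,u_3)$.
We claim that
\[
c(\sigma\sigma')=\psi_2(\sigma)c(\sigma')+c(\sigma)\psi_3(\sigma')\qquad(\sigma,\sigma'\in\Gal_{k_\wp}).
\]
It suffices to check this in each $\rho_\Pi$ as above, where it is a polynomial identity in upper triangular matrices.
So we may assume that $\tau$ is diagonal with distinct entries.
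Then $u_2$ and $u_3$ are multiples of the second and third diagonal matrix units.
Thus $c(\sigma)$ is a fixed multiple of $g_{32}\sigma_{23}$, and the claim follows.
The same computation in the irreducible representation $\rho_x$ shows that, for suitable $g$, the class of $x\circ c$ is a non-zero multiple of $q_x$.

Let $A$ be a finite quotient of $e\T$. Local duality gives
\[
\HH^1(\Gal_{k_\wp},A(\cyc\cdot\alpha^{-2}))\cong\HH_1(\Gal_{k_\wp},A(\alpha^{-2}))\longrightarrow\HH_1(\Gal^{\mathrm{ab}}_{k_\wp},A(\alpha^{-2})).
\]
If $\alpha$ acts trivially on $A$, this is the Kummer isomorphism up to sign.
The image of $c/\psi_3$ is represented by a cycle $\sum t_i\otimes b_i$.
By compactness we can choose $b_i\in e\T$ that work for all $A$.
After multiplying $b_i$ by a power of $\alpha(t_i)$, the cycle condition is the relation in (a).
Finally we multiply all $b_i$ by $f$.

For (b) we may assume that the form $\Psi$ lies in one of the $\Pi$ above and that $e\Psi\neq0$.
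Then $\alpha^2$ is unramified on $e\Psi$, so (a) reads $b_0(\alpha(\varpi)^2-1)e\Psi=0$.
It remains to exclude $\alpha^2=1$.
In that case $\Pi_\wp$ is of type IIa or IIb in the notation of \cite{RS}.
For type IIa, the part of the Siegel Jacquet module on which $d(\varpi)$ acts by a unit is a twist of the Steinberg representation \cite[Table A.3]{RS}.
It has no vector fixed by $K^{(0)}$ or $K^{(1)}$, whereas $\Psi$ provides one.
For type IIb, the parameter has no monodromy and contains $\alpha|\cdot|^{\pm1/2}$.
This contradicts purity.
\end{proof}

\subsection{Extensions in the Jacquet module}
Let $\Phi\neq0$ be an integral cusp form of weight $2$ and level $K(m)$ with Hecke eigenvalues $x$.
Suppose given, for all $n$, an $\SL_2(k_\wp)$-equivariant map
\[
\iota_n\colon\St(R_n)\longrightarrow\W_n\qquad\text{with }\iota_n(\cf_\OO)=\Phi.
\]
It is unique, because $\cf_\OO$ generates $\St(R_n)$.

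\begin{Def}
A continuous homomorphism $\lambda\colon k_\wp^\times\to R$ is \emph{extendable} if there is $c\in R\setminus\{0\}$ such that, for every $n$, the map $c\,\iota_n$ extends equivariantly to $\E_\lambda(R_n)$.
\end{Def}
The obstruction lies in $\HH^1(\SL_2(k_\wp),\W_n)$ and is linear in $\lambda$.
So the extendable homomorphisms form a saturated $R$-submodule.

\begin{Pro}\label{galside}
A homomorphism $\lambda$ is extendable if and only if $\lambda(q_x)=0$.
\end{Pro}
\begin{proof}
Suppose that $\lambda(q_x)=0$, and fix $n$.
Let $K_0\subseteq\SL_2(\OO)$ be the group of matrices that are upper triangular modulo a high power of $\wp$.
Through the upper left entry, $\lambda\bmod p^n$ is a homomorphism on $K_0$. Let $K_0'$ be its kernel.
By Lemma \ref{lifting}(b), $\Phi$ is modulo $p^n$ the trace of a classical element $\Psi$.
Put
\[
\Phi'=-b_0\sum_{g\in K_0/K_0'}\lambda(g)\,g\Psi.
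\]
Then for $y\in\OO^\times$ we have
\begin{equation}\label{deform}
(\alpha(y)^2-1)\Phi'=\lambda(y)\,x(b_0)\Phi.
\end{equation}
By Proposition \ref{relation}(a),
\[
(\alpha(\varpi)^2-1)\Phi'=-\sum_{i\geq1}x(b_i)\lambda(t_i)\Phi=\lambda(\varpi)\,x(b_0)\Phi.
\]
So \eqref{deform} holds for all $y\in k_\wp^\times$.

We now use Emerton's adjunction \cite[Theorem 4.4.6]{Em}.
For a character $\mu$ of the diagonal torus with values in a finite $R$-algebra, it identifies equivariant maps from the smooth principal series of $\mu$ to $\W_n$ with Hecke equivariant maps $\mu\to\W_n^{N_2(\OO)}$.
Take $\mu=1+X\lambda$ over $R_n[X]/X^2$, and the map $1\mapsto\Phi'$, $X\mapsto x(b_0)\Phi$.
The principal series is a self-extension of $C(\mathbb{P}^1(k_\wp),R_n)$.
By uniqueness in the adjunction, our map is $x(b_0)\iota_n$ on the submodule.
Pull back to the constants in the quotient and divide by the constants in the submodule.
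The result is $\E_{\pm\lambda}(R_n)$, so $\lambda$ is extendable.

For the converse it suffices to show that $\ord$ is not extendable.
The functions $\min(\ord z,0)$ and $\min(\ord z,-1)$ lie in $\E_{\ord}$.
They are fixed by $K^{(0)}$ and $K^{(1)}$ respectively, and their difference is $\cf_\OO$.
So if $c\,\iota_n$ extends, then $c\Phi=\Psi_0-\Psi_1$ with $\Psi_i\in\W_n^{K^{(i)}}$.
After averaging over a large lattice $N_0\supseteq N(\OO)$, a representative of $\Psi_i$ is fixed by $K^{(i)}$.
By (I1) it descends to a level with $K_0=K^{(i)}$.
We may take $N_0$ to be a multiple of a fixed lattice.
These levels are conjugate under powers of $d(\varpi)$, so the exponent $s$ of Lemma \ref{lifting}(a) does not depend on $n$.

The classical element $p^s(c\Phi-\Psi_0+\Psi_1)$ vanishes in $\W_n$.
Hence it is killed by a power of $\xi(\varpi)$, and so by $e$.
By Proposition \ref{relation}(b) we get $p^sc\,x(b_0)\Phi\equiv0\bmod p^n$ for all $n$.
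This is a contradiction.
\end{proof}

\section{Theta lifts}
We construct $\Phi$ and $\iota_n$ from $\pi$ and show that the automorphic $\LI$-invariant consists of extendable homomorphisms.
In this section $F$ is a quadratic extension of the totally real field $k$ with $\delta\geq1$, and $\wp=\p\bar\p$ is split.
We assume that \eqref{ordinary} holds at $\bar\p$ with $\xi_0\neq1$.

\subsection{The classical lift}
Let $D$ be ramified exactly at the real places of $F$, so that $q=\delta$.
It descends to $k$.
Hence there is a four-dimensional quadratic space $(V,Q)$ over $k$ with $\mathrm{PGSO}(V)=\mathrm{Res}_{F/k}G$.
After scaling, it has signature $(3,1)$ below the complex places of $F$ and $(4,0)$ at the other real places.
Put $H=\SO(V)$ and $\Gamma=H(k)^+$.
Let $\DD$ be the symmetric space, a product of $\delta$ hyperbolic $3$-spaces, and let $Y_U=\Gamma\backslash\DD\times H(\A_k^\infty)/U$.

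A vector $\phi\in\pi_D^\infty$ gives a harmonic $\delta$-form on $Y_U$.
A Schwartz function $\varphi$ on $V(\A_k^\infty)^2$ gives the Kudla--Millson theta kernel $\theta(\varphi_{\mathrm{KM}}\otimes\varphi)$, a closed $2\delta$-form.
By \cite{KM},
\[
\Theta(\phi,\varphi)=\vol(U)\int_{Y_U}\phi\wedge\theta(\varphi_{\mathrm{KM}}\otimes\varphi)
\]
is a holomorphic form of weight $2$ on $\Symp_4$.
We extend it to similitudes as in \cite{HST,Ro}.
On each component of $X_K$ the extension is either zero or given by the same formula, with $(\phi,\varphi)$ translated away from $p$.

\begin{Lem}
The lift $\Theta$ is non-zero and takes values in cusp forms.
\end{Lem}
\begin{proof}
Since $\pi_\p\not\cong\pi_{\bar\p}$, the local lift at $\wp$ to $\SL_2$ vanishes.
This gives cuspidality by the tower property.
For the same reason $\pi$ is not Galois invariant.
So every choice of local extensions of $\pi_D$ to $\mathrm{GO}(V)$, almost all unramified, is cuspidal automorphic \cite{HST,Ro}.
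By Takeda's theorem \cite[Theorem 1.2]{Ta}, its global lift to $\GSp_4$ is non-zero if all local lifts are.
At every finite place some extension has a non-zero lift, and almost everywhere the unramified one does \cite{Ro}.
At definite places we take the trivial representation.

At a place of signature $(3,1)$, the $\SO(3)$-types of $\pi_v$ have dimensions $3,5,7,\dots$.
Take the extension to $\mathrm O(3,1)$ in which the first is the type $\wedge^2\boxtimes1$ of $\mathrm O(3)\times\mathrm O(1)$.
Hecke's integral is, up to scalars, the only $\C^\times$-invariant functional on $\pi_v$, and it is non-zero on $e_1\wedge e_2$.
It is therefore invariant under the whole stabilizer $\mathrm O(1,1)$ of $(e_1,e_2)\in V_v^2$.
Integrating over the closed orbit of this pair shows that the local lift is non-zero.
The type $\wedge^2\boxtimes1$ has minimal degree.
Its joint harmonics are the Gaussian times the minors $x_{a1}x_{b2}-x_{b1}x_{a2}$ with $a,b\leq3$, and these are the coefficients of $\varphi_{\mathrm{KM}}$.
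By \cite[\S4]{Ho} they have non-zero image in the local lift.
\end{proof}

Fix $\phi^\wp$ and $\varphi^\wp$ away from $\wp$ for which the lift is not identically zero.
As the data at $\wp$ vary, the lifts span the local theta lift $\Pi_\wp$ of $\pi_\p\boxtimes\pi_{\bar\p}$.
By \cite[Theorem 8.2]{GT} it has type IIa if $\pi_{\bar\p}$ is a principal series, and type Va otherwise.
Its Siegel Jacquet module $(\Pi_\wp)_N$ has length $3$, respectively $2$ \cite[Table A.3]{RS}.

Write $V_\wp=k_\wp^2\otimes k_\wp^2$, with factors corresponding to $\p$ and $\bar\p$.
A pair $([m,\nu],h)$, where $h$ has similitude $\nu$, acts on Schwartz functions by $\varphi(x)\mapsto\varphi(h^{-1}xm)$.
The operator $e_{N_0}$ multiplies by the characteristic function of the set where the Gram matrix lies in the dual of $N_0$.
Taking Jacquet modules is thus restriction to the cone $\mathcal C$ of pairs that span a totally isotropic subspace.

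Let $x_0=(e_1\otimes e_1,e_2\otimes e_1)\in\mathcal C$.
Its stabilizer in $H_\wp$ is the upper unipotent group $N'$ of the second factor, and
\begin{equation}\label{x0}
(g,1)x_0=x_0g,\qquad(1,\diag(y,y'))x_0=x_0y.
\end{equation}
Fix $K_{\bar\p}\subseteq\PGL_2(\OO)$ open, containing $N'(\OO)$ and fixing $\phi_0$.
For $f\in\pi_\p^{K_\p}$ let $U_\wp\subseteq H_\wp$ be the preimage of $K_\p\times K_{\bar\p}$, and put
\[
j(f)=\vol(U_\wp)^{-1}\,\Theta(f\otimes\phi_0\otimes\phi^\wp,\ \cf_{U_\wp x_0}\otimes\varphi^\wp)\in(\Pi_\wp)_N.
\]
Here $\cf_{U_\wp x_0}$ is extended from $\mathcal C$ in any way.
The group $U_\wp\cap N'$ does not depend on $K_\p$. So for $K_\p'\subseteq K_\p$ we have
\begin{equation}\label{trace}
\sum_{u\in U_\wp/U'_\wp}u\,\cf_{U'_\wp x_0}=\cf_{U_\wp x_0},
\end{equation}
and $j$ is well defined.
By \eqref{x0} and \eqref{ordinary},
\[
[g,\det g]\,j(f)=j(gf),\qquad d(y)\,j(f)=\xi_0(y)j(f).
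\]

\begin{Lem}
The map $j$ is injective.
\end{Lem}
\begin{proof}
The stabilizer of a pair in $\mathcal C$ of rank at most one contains the stabilizer of an isotropic vector.
Up to conjugation, that group is generated by the two upper unipotent groups and the elements $(\diag(y,1),\diag(y^{-1},1))$.
On the Jacquet module of $\pi_\p\boxtimes\pi_{\bar\p}$ these elements act through $\xi_0^{-1}$ and possibly $\xi_0|\cdot|$.
Both characters are non-trivial, so such pairs contribute no coinvariants.
The two orbits of rank two therefore give a surjection of $M(k_\wp)$-modules
\[
\big(\pi_\p\otimes J(\pi_{\bar\p})\big)\oplus\big(J(\pi_\p)\otimes\pi_{\bar\p}\big)\longrightarrow(\Pi_\wp)_N,
\]
where $J$ is the Jacquet functor of $\PGL_2$.
Both sides have the same length, so it is an isomorphism.
The map $j$ is its restriction to $\pi_\p\otimes\phi_0$, and $\phi_0$ has non-zero image in $J(\pi_{\bar\p})$ by \eqref{ordinary}.
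\end{proof}

Let $\Phi\in\Pi_\wp$ be Casselman's canonical lift of $j(\cf_\OO)$.
It is a non-zero cusp form of weight $2$, fixed by $N_2(\OO)N(\OO)$, with $\xi(y)\Phi=\beta(y)\Phi=\xi_0(y)\Phi$.
We take $Z_0$ and $K^\wp$ so small that they fix $\Phi$, and that their intersections with $\Symp_4$ fix $\varphi^\wp$ and all the functions $\cf_{U_\wp x_0}$.
This is possible by \eqref{x0}.

\subsection{The integral lift}
We work on the tower over one component of $X_K$, and write $\varphi^\wp$ for the translate that belongs to it.
Let $\Sc^\wp$ be the $\OO_{\C_p}$-span of the $H(\A_k^{\wp,\infty})$-translates of $\varphi^\wp$, and put
\[
\Sc=C_c^\infty(V_\wp^2,\OO_{\C_p})^{Z_0\cap\Symp_4}\otimes\Sc^\wp.
\]
Integrating the theta kernel over a class $z\in\HH_{2\delta}(\Gamma,\Sc)$ gives a modular form $\Theta(z)$.

\begin{Pro}\label{integral}
There are a constant $c\neq0$ and, for all $n$, maps
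\[
\vartheta_n\colon\HH_{2\delta}(\Gamma,\Sc/p^n)\longrightarrow\V_n
\]
that commute with $\SL_2(k_\wp)$ and with the operators $e_{N_0}$.
For $z\in\HH_{2\delta}(\Gamma,\Sc)$, the form $c\,\Theta(z)$ is integral and reduces to $\vartheta_n(z)$.
\end{Pro}
\begin{proof}
\emph{Step 1: an algebraic theta class.}
Let $A$ be our abelian scheme over an affine base $B$.
For a small $\OO_k$-lattice $\Lambda\subseteq V$, the polarization and the bilinear form with $b(x,x)=Q(x)$ define an isogeny from $A\otimes_{\OO_k}\Lambda$ to its dual.
Pulling back the Poincar\'e bundle along its graph gives a rigidified line bundle $\mathcal M$, compatibly in $\Lambda$.
By our choice of signatures, $\mathcal M$ is non-degenerate of index $2\delta$.
By the index theorem \cite[\S16]{Mu} its cohomology is concentrated in degree $2\delta$.
Hence it is locally free and commutes with base change. Put
\[
\cH=\varinjlim_\Lambda\HH^{2\delta}(A\otimes\Lambda,\mathcal M).
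\]
The group $\Gamma$ acts on the scheme $\varprojlim A\otimes\Lambda$ and on $\mathcal M$, preserving the rigidification.
Restriction to the zero section is therefore a morphism $\cH[-2\delta]\to B$ in the derived category of $B[\Gamma]$-modules.
For every $B$-module $B'$ it induces
\begin{equation}\label{edge}
\HH_{2\delta}(\Gamma,\cH\otimes_BB')\longrightarrow B'.
\end{equation}
These maps are functorial in $B'$ and compatible with base change.
They depend on $A$ only up to polarized quasi-isogeny.

\emph{Step 2: comparison over $\C$.}
Let $A=A_\tau$ be a complex fibre.
In the limit over $\Lambda$, the smooth sections of $\mathcal M$ form the Schr\"odinger model of the adelic Heisenberg group on Schwartz functions on $V(\A_k)^2$.
Evaluation at zero is the theta distribution.
The operator $\bar\partial$ acts on the Archimedean factor as $e_\tau\circ d\circ e_\tau^{-1}$, where $e_\tau(x)=\exp(2\pi i\operatorname{tr}\tau Q(x))$.
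At $\tau=i$ this complex is a tensor product of one-variable complexes $\partial_x\pm4\pi x$.
So its cohomology is a line in degree $2\delta$.

A point of $\DD$ is a family of oriented negative lines.
Let $x^-_{v,1},x^-_{v,2}$ be the coordinates of $x\in V_v^2$ along the line at $v$.
On $V_\infty^2\times\DD$ consider
\[
\Upsilon=e_i\cdot\bigwedge_{v,a}\exp\big(-4\pi(x^-_{v,a})^2\big)\,dx^-_{v,a}.
\]
This form is $H_\infty^+$-invariant, with Schwartz coefficients.
It is a cocycle for the sum of $\bar\partial$ and the de Rham differential of $\DD$.
Its component of degree $0$ on $\DD$ generates the cohomology line.
Its component of degree $2\delta$ on $\DD$ is a non-zero multiple of $\varphi_{\mathrm{KM}}$.

Each factor $\mathrm U(2)$ of the stabilizer of $i$ acts on the generator by $\det^2$.
Indeed, at a definite place the Gaussian has weight $2$.
At an indefinite place the Gaussian and $dx^-_{v,1}\wedge dx^-_{v,2}$ have weight $1$ each.
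Translating $\varphi\otimes\Upsilon$ by $\Symp_4(k_\infty)$ thus defines a section $s(\varphi)$ of $\cH\otimes\omega^2$ for every Schwartz function $\varphi$ on $V(\A_k^\infty)^2$.
It is holomorphic, because Siegel space has no non-zero invariant $(0,1)$-form.
It is algebraic, because the boundary has codimension at least $2$.
The map $s$ is equivariant for $\Gamma$, for $\Symp_4(\A_k^\infty)$ and for the finite Heisenberg group.
The cocycle $\Upsilon$ shows that $s$ followed by \eqref{edge} is a non-zero multiple of $\Theta$.

\emph{Step 3: integrality.}
We claim that, after scaling, $s(\Sc)$ consists of integral sections on the $\X_K$.
Finitely many functions $\varphi_i^\wp$ generate $\Sc^\wp$ under $\Gamma$, and $\Gamma$ preserves integrality.
Fix a lattice $\Lambda_\wp\subseteq V_\wp$.
By quasi-compactness we can scale $s$ so that the sections $s(\cf_{\Lambda_\wp^2}\otimes\varphi_i^\wp)$ are integral.

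Every $\OO_{\C_p}$-valued Schwartz function on $V_\wp^2$ is obtained from $\cf_{\Lambda_\wp^2}$ by translations, multiplications by characteristic functions and linear combinations.
It suffices to check at $\OO_{\C_p}$-points that these operations preserve integrality.
Translations act through torsion points of the theta group scheme of $\mathcal M$, so they do.
Multiplications by characteristic functions are sums of eigenprojectors for the standard Lagrangian.
By the definition of $\X_K$, this Lagrangian corresponds to the multiplicative part of $(A\otimes\Lambda)[\wp^\infty]$.
Over a finite isotropic subgroup of multiplicative type the theta group scheme is diagonalizable.
Its eigenprojectors are therefore integral. This proves the claim.

Now let $\vartheta_n$ be $s$ followed by \eqref{edge} for $B'=\omega^2/p^n$, glued over the affine opens of $\X_K$.
Equivariance for $\SL_2(k_\wp)$ follows from that of $s$ and from isogeny invariance.
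By (I2), $e_{N_0}$ is a linear map of modules over the structure sheaf of the lower level.
We have $s\circ e_{N_0}=(1\otimes e_{N_0})\circ s$, as this holds in characteristic zero.
So $\vartheta_n$ commutes with $e_{N_0}$ by the functoriality of \eqref{edge} in $B'$.
\end{proof}

\begin{Pro}\label{autside}
After scaling $\Phi$, the maps $\iota_n$ exist, and every $R$-valued $\lambda\in\LI_\p(\pi)$ is extendable.
\end{Pro}
\begin{proof}
The group $\SL_2(k_\wp)$ preserves each of the finitely many components, so we treat them one at a time.
Let $\overline\Sc$ be the quotient of $\Sc$ given by restriction to $\mathcal C$.
Passing to the limit along the $e_{N_0}$, Proposition \ref{integral} gives maps $\HH_{2\delta}(\Gamma,\overline\Sc/p^n)\to\W_n$.
Let $U=U_\wp U^\wp$, where $U^\wp$ is small and fixes $\phi^\wp$ and $\varphi^\wp$.
Poincar\'e duality and the $H(\A_k^\infty)$-equivariant map $\cf_U\mapsto\cf_{U_\wp x_0}\otimes\varphi^\wp$ give
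\[
\HH^\delta_c(Y_U,R_n)\cong\HH_{2\delta}\big(\Gamma,C_c(H(\A_k^\infty)/U,R_n)\big)\longrightarrow\HH_{2\delta}(\Gamma,\overline\Sc/p^n)\longrightarrow\W_n.
\]
By \eqref{trace} these maps are compatible with pullback as $K_\p$ shrinks.
By \eqref{x0} their limit is $\SL_2(k_\wp)$-equivariant.

Let $\kappa$ be an integral class corresponding to a multiple of $\phi_0\otimes\phi^\wp$.
Evaluate it on $\St(R_n)$, pull back to $Y_U$ and apply the limit map.
By the last assertion of Proposition \ref{integral}, the result is the reduction of a fixed non-zero multiple of $j$.
After scaling, this is $\iota_n$.
For $\lambda\in\LI_\p(\pi)$, the same construction applied to \eqref{completed} extends a fixed non-zero multiple of $\iota_n$ to $\E_\lambda(R_n)$.
\end{proof}

\section{Relation with Galois representations}
We combine the results of the previous sections.
Let $F$ be any quadratic extension of a totally real field $k$, and let $\bar\p$ be the conjugate of $\p$, which may equal $\p$.

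\subsection{Equality of L-invariants}
By \cite[Theorem 2.7.3]{BCGP} there is a semisimple representation $\rho\colon\Gal_F\to\GL_2(\Omega)$ with determinant $\cyc$ and with $\operatorname{tr}\rho(\mathrm{Frob}_\fl)=a_\fl$ for almost all $\fl$.
Let $\rho_\p$ be its restriction to $\Gal_{F_\p}$.

\begin{Def}
We say that $\rho_\p$ is of \emph{Tate type} if it is a non-crystalline extension of $1$ by $\cyc$, that is, an extension whose Kummer class $q_\rho$ has $\ord(q_\rho)\neq0$.
Its \emph{Fontaine--Mazur $\LI$-invariant} is then
\[
\LI^{FM}(\rho_\p)=\{\lambda\in\Hom_{\mathrm{cont}}(F_\p^\times,\Omega)\mid\lambda(q_\rho)=0\}.
\]
\end{Def}
This is the shape of $\rho_\p$ that local-global compatibility predicts.

\begin{Thm}\label{main}
Suppose that $\rho_\p$ is of Tate type. If $\bar\p\neq\p$, suppose that $\pi$ is ordinary at $\bar\p$. Then
\[
\LI_\p(\pi_D)^\epsilon=\LI^{FM}(\rho_\p)
\]
for every quaternion algebra $D$ as in the setup and every sign $\epsilon$.
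\end{Thm}
\begin{proof}
For totally real $F$ this is known \cite{GR,Sp2}, so assume $\delta\geq1$.
By Theorem \ref{indep} we may choose $D$ and $\epsilon$.
By Proposition \ref{split} we may assume $\bar\p\neq\p$, since $\pi_L$ is Steinberg, and hence ordinary, at $\PP'$.
We may also twist by a quadratic character that is trivial at $\p$.
There are at least four choices for its component at $\bar\p$.
So we can arrange that $\xi_0\neq1$ and $\rho_{\bar\p}^{\mathrm{ss}}\not\cong1\oplus\cyc$.

Let $\Phi$ and $\iota_n$ be as in Proposition \ref{autside}.
At almost every prime of $k$ that splits in $F$, the form $\Phi$ is an eigenform, and its Satake parameter is the sum of the two parameters of $\pi$.
Applying a spherical Hecke operator to $\Phi$, to the $\iota_n$ and to their extensions, we may assume that $\Phi$ is a non-zero eigenform for all Hecke operators.
Its reductions are classical.
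So it defines a continuous character $x$ of $e\T$, with $x\circ\alpha=1$.

By Chebotarev's theorem, $\rho_x|_{\Gal_F}$ is the sum of $\rho$ and its conjugate.
The representation $\rho$ is absolutely irreducible, because it is semisimple and $\rho_\p$ is not.
It differs from its conjugate at $\p$.
Hence $\rho_x$ is absolutely irreducible, and ($*$) holds with $\rho_1=\rho_\p$ and $\rho_2=\rho_{\bar\p}$.
Propositions \ref{autside} and \ref{galside} now give $\LI_\p(\pi)\subseteq\LI^{FM}(\rho_\p)$.
Both sides are hyperplanes.
\end{proof}

\subsection{Elliptic curves}
We call an elliptic curve $E/F$ \emph{modular} if there is a cuspidal $\pi$ whose local components correspond to $E$ at all places.
Then $\rho$ is the $p$-adic Tate module of $E$.
If $E$ has split multiplicative reduction at $\p$, then $\rho_\p$ is of Tate type, and $q_\rho$ is the Tate period $q_{E,\p}$.
The automorphic period of \cite{GMS} and \cite[\S2]{Ge} is an element $q_{\pi,\p}\in F_\p^\times$ with $\LI_\lambda(\pi_D)^\epsilon=\lambda(q_{\pi,\p})/\ord(q_{\pi,\p})$ for all $\lambda$.

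\begin{Cor}\label{periods}
Let $E/F$ be modular, with split multiplicative reduction at $\p$ and with potentially ordinary or potentially multiplicative reduction at $\bar\p$.
Then $q_{\pi,\p}^\Z$ and $q_{E,\p}^\Z$ are commensurable, for every $D$ and $\epsilon$.
\end{Cor}
\begin{proof}
By Theorem \ref{main}, every $\lambda$ kills $q_{\pi,\p}^{\ord(q_{E,\p})}q_{E,\p}^{-\ord(q_{\pi,\p})}$.
So this element is a root of unity.
\end{proof}

Suppose that $E$ is modular and has good ordinary or multiplicative reduction at all primes above $p$.
Then its cyclotomic $p$-adic $L$-function $L_p(E,s)$ is defined \cite{De}.
We centre it at $s=0$.
We write $\Omega_E$ for the complex period and $e_v(E)$ for the modified Euler factors in its interpolation formula.

\begin{Cor}[Exceptional zero conjecture]\label{ezc}
Let $F$ be a quadratic extension of a totally real field and let $E/F$ be as above.
Let $S$ be the set of primes above $p$ of split multiplicative reduction, and put $r=\#S$.
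Then $L_p(E,s)$ vanishes to order at least $r$ at $s=0$, and
\[
\frac{L_p^{(r)}(E,0)}{r!}=\prod_{\p\in S}\frac{\log_pN_{F_\p/\Q_p}(q_{E,\p})}{\ord_\p(q_{E,\p})}\prod_{v\mid p,\ v\notin S}e_v(E)\cdot\frac{L(E,1)}{\Omega_E}.
\]
\end{Cor}
\begin{proof}
With $q_{\pi,\p}$ in place of $q_{E,\p}$, this is the main theorem of \cite{Sp}, which was extended to arbitrary number fields in \cite[Theorem 4.17]{Be}.
Corollary \ref{periods} applies at every $\p\in S$.
\end{proof}

\begin{Rem}
Ordinarity at $\bar\p$ is used to make $\Phi$ survive in $\W_n$, and we do not know how to remove it from Theorem \ref{main}.
We do not prove that $\rho_\p$ is always of Tate type, nor the part of the conjecture of \cite{GMS} that asserts the existence of $E$.
The Galois representations quoted from \cite{Mok,BCGP} rest on Arthur's classification for $\GSp_4$.
Theorem \ref{indep} does not use them.
\end{Rem}

\end{document}
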